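\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dv}{\operatorname{div}}

\title{Pointwise gradient bounds up to the boundary\\ for a class of nonlinear elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Dirichlet and Neumann problems for elliptic systems with Uhlenbeck structure in any bounded convex domain, the flux is shown to be bounded pointwise by the first-order Riesz potential of the datum. The $p$-Laplace system is covered for every $p>1$ and $n\ge2$. In a Lipschitz domain the same bound holds, up to an explicit factor measuring the deviation from convexity. The Cianchi--Maz'ya theorem on global boundedness of the gradient for data in $L^{n,1}$ is also extended to the plane, to non-monotone coefficients and to a wider class of domains.
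\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{{\it Mathematics Subject Classifications:} 35B45, 35J57, 35J92. {\it Keywords:} Nonlinear elliptic systems, Dirichlet problems, Neumann problems, Riesz potentials, convex domains, Lipschitz continuity.}}

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{sys}
-\dv\big(a(|\nabla u|)\nabla u\big)=f\quad\text{in }\Omega,
\end{equation}
with $u=0$ or $\partial u/\partial\nu=0$ on $\partial\Omega$. The set $\Omega\subset\R^n$, $n\ge2$, is open, bounded and connected, and $u$, $f$ take values in $\R^N$, $N\ge1$. The model is the $p$-Laplace system, for which $a(t)=t^{p-2}$. We write $b(t)=a(t)t$.

Cianchi and Maz'ya \cite{CM1} proved that
\begin{equation}\label{cm}
\|\nabla u\|_{L^\infty(\Omega)}\le Cb^{-1}\big(\|f\|_{L^{n,1}(\Omega)}\big)
\end{equation}
if $n\ge3$, $a$ is monotone and satisfies \eqref{ind} below, and $\Omega$ is convex or has a boundary of class $W^2L^{n-1,1}$. In the plane their method requires $f\in L^q$ with $q>2$. We show that, in the same domains and in every dimension,
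\begin{equation}\label{riesz}
b(|\nabla u(x)|)\le C\int_\Omega\frac{|f(y)|}{|x-y|^{n-1}}\,dy\qquad\text{for a.e. }x\in\Omega .
\end{equation}
This is the bound that the Green function gives for the Laplacian. It contains \eqref{cm}, and turns every mapping property of the Riesz potential into a global gradient estimate. For \eqref{riesz} we assume that $ta'(t)/a(t)$ is uniformly continuous in $\log t$. Without this assumption we prove a bound by a larger potential, which still gives \eqref{cm} for all $n\ge2$.

Interior estimates of the type \eqref{riesz} for scalar equations go back to Duzaar and Mingione \cite{DM1} and to Kuusi and Mingione \cite{KM1}. Recent developments of the theory with measure data can be found in \cite{Ba,DKM}. For systems, the interior estimate was proved in \cite{KM3} for $p\ge2$, and in \cite{CKW} for superquadratic Orlicz growth. Interior bounds for systems with $f\in L^{n,1}$ are the subject of \cite{DM2,KM2}.

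Less is known at the boundary. The closest result is that of Dong and Zhu \cite{DZ}. They bound the gradient pointwise by the Riesz potential for the scalar Dirichlet problem in $C^{1,\rm Dini}$ domains when $\frac{3n-2}{2n-1}<p<2$, and by the supremum of this potential when $1<p<2$. The boundary estimate of \cite{NP}, in Reifenberg flat domains, contains a negative power of the distance from $\partial\Omega$. In the domains of \cite{CM1}, the rearrangement of the gradient is estimated in \cite{CM2} for scalar problems. Extensions of \eqref{cm} in other directions concern non-uniformly elliptic systems in convex domains with $n\ge3$ \cite{DP}, and anisotropic equations \cite{AC}. We are not aware of a previous proof of \eqref{riesz} for nonlinear problems in general convex domains, even for $N=1$.

Potential estimates are usually derived from the decay of the oscillation of $\nabla v$, where $v$ solves the homogeneous problem. No such decay is available at the boundary of a convex domain, where $\nabla v$ may be discontinuous. We rely instead on one-sided information. The energy density of $v$ is a subsolution up to the boundary, a fact used by Banerjee and Lewis \cite{BL}. Hence, on passing to a smaller scale, either the maximum of $|\nabla v|$ drops, or $\nabla v$ is close to a constant matrix $Q$. In the second case the domain is almost invariant in certain directions determined by $Q$. This turns out to be enough to treat the linearized system with data in $L^1$. The errors of the linearization are then absorbed by the drop of the maximum.

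Several tools come from earlier work. The distinction between a degenerate and a linearized regime, and the approximation of solutions with small $L^1$ data, follow the ideas of \cite{KM3}. Radial truncation for systems appears in \cite{DHM}, and Lipschitz truncation in \cite{AF}. The iteration of levels is in the spirit of \cite{KiM}, and the compactness argument for linear systems in that of \cite{AL}.

\section{Main results}\label{sec:main}

Let $a:(0,\infty)\to(0,\infty)$ be of class $C^1$, and set $\kappa(t)=ta'(t)/a(t)$. We always assume that
\begin{equation}\label{ind}
-1<i_a:=\inf\kappa\le s_a:=\sup\kappa<\infty .
\end{equation}
No monotonicity of $a$ is required. For the estimates by the Riesz potential we also assume that
\begin{equation}\label{uc}
t\mapsto\kappa(e^t)\ \text{ is uniformly continuous on }\R .
\end{equation}
This holds whenever $a\in C^2$ and $t^2|a''(t)|\le Ca(t)$. Examples are $t^{p-2}$, $(1+t^2)^{(p-2)/2}$ and $t^{p-2}+t^{q-2}$, with $p,q>1$.

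Throughout this section $f\in L^1(\Omega,\R^N)$, and $u$ is a weak solution, in the sense of Section \ref{sec:spaces}, of either the Dirichlet or the Neumann problem for \eqref{sys}. The constants depend on $n$, $N$, $i_a$, $s_a$ and $\Omega$ (with the charts chosen below). When \eqref{uc} is assumed, they also depend on the modulus of continuity in it.

\begin{theorem}\label{th:convex}
Let $\Omega$ be any bounded convex domain in $\R^n$, $n\ge2$. Assume \eqref{ind} and \eqref{uc}. Then \eqref{riesz} holds.
\end{theorem}

This is a special case of a result for Lipschitz domains. For such a domain fix $L,R>0$ and, for each $z\in\partial\Omega$, Cartesian coordinates $x=(x',x_n)$ with origin $z$ and an $L$-Lipschitz function $\psi_z$, with the following property: inside $\{|x'|<R,\ |x_n-\psi_z(x')|<R\}$, the set $\Omega$ agrees with $\{x_n>\psi_z(x')\}$. For $\rho\ge2$ set
\[
\omega_\rho(z,r)=\inf_\phi\Big(\fint_{\{|x'|<r\}}|\nabla\psi_z-\nabla\phi|^\rho\,dx'\Big)^{1/\rho},
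\]
where $\phi$ ranges over the \emph{convex} $L$-Lipschitz functions. Given $x\in\Omega$, let $z$ be a nearest point of $\partial\Omega$, let $d(x)=|x-z|$, and put
\[
\mathcal D_\rho(x)=\int_{\min\{d(x),R\}}^R\omega_\rho(z,r)\,\frac{dr}r .
\]
In a convex domain the charts can be chosen so that $\mathcal D_\rho=0$.

\begin{theorem}\label{th:lip}
Let $\Omega$ be a bounded Lipschitz domain in $\R^n$, $n\ge2$. Assume \eqref{ind} and \eqref{uc}. Then
\[
b(|\nabla u(x)|)\le Ce^{C\mathcal D_2(x)}\int_\Omega\frac{|f(y)|}{|x-y|^{n-1}}\,dy\qquad\text{for a.e. }x\in\Omega .
\]
\end{theorem}

When \eqref{uc} is dropped, we use the potential
\[
\mathbf P_kf(x)=\int_0^\infty\Big(r^{k-n}\int_{\Omega\cap B_r(x)}|f|^k\,dy\Big)^{1/k}\frac{dr}r,\qquad1\le k<n .
\]
For $k=1$ it is a multiple of the Riesz potential of $|f|$.

\begin{theorem}\label{th:gen}
Let $\Omega$ be a bounded Lipschitz domain in $\R^n$, $n\ge2$. Assume only \eqref{ind}. There exist $k\in(1,n)$ and $\rho\in[2,\infty)$, depending on $n,N,i_a,s_a,L$, such that
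\[
b(|\nabla u(x)|)\le Ce^{C\mathcal D_\rho(x)}\,\mathbf P_kf(x)\qquad\text{for a.e. }x\in\Omega .
\]
\end{theorem}

The following consequence contains the four gradient bounds of \cite{CM1}.

\begin{corollary}\label{cor}
Let $n\ge2$ and assume \eqref{ind}. Suppose that $\Omega$ is locally the epigraph of a sum $\psi_1+\psi_2+\psi_3$, where $\psi_1$ is convex, $\psi_2\in W^2L^{n-1,1}$ (for $n=2$, $\psi_2''\in L\log L$), and $\nabla\psi_3$ is Dini continuous. Then \eqref{cm} holds. If \eqref{uc} is in force, then \eqref{riesz} holds as well.
\end{corollary}

\begin{remark}
By \eqref{riesz}, $b(|\nabla u|)$ belongs to $L^{nq/(n-q)}(\Omega)$ if $f\in L^q$ with $1<q<n$, and to $L^{n/(n-1),\infty}(\Omega)$ if $f\in L^1$. Since the constants do not depend on $u$ and $f$, estimate \eqref{riesz} passes to solutions with measure data that are obtained by mollifying the datum, whenever the gradients converge a.e.
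\end{remark}

\begin{remark}
The exponential factor has the right form. Let $n=2$, $a=1$, and let $\Omega$ agree near $0$ with $\{x_2>-\ve|x_1|\}$, for a small $\ve>0$. On the $x_2$-axis, $\mathcal D_2(x)\le\ve\log(R/d(x))$. The usual corner singularity, multiplied by a cut-off function, is a solution whose datum vanishes near $0$. Its gradient grows like $d(x)^{-c}$ along this axis, with $c$ comparable to $\ve$.
\end{remark}

\begin{remark}
We do not know whether \eqref{uc} can be removed from Theorems \ref{th:convex} and \ref{th:lip}. It is used only in Step 2 of the proof of Proposition \ref{comp}.
\end{remark}

\section{Function spaces and local coordinates}\label{sec:spaces}

Set $B(t)=\int_0^tb$, and $A(\xi)=a(|\xi|)\xi$ for $\xi\in\R^{N\times n}$. The Orlicz--Sobolev space $W^{1,B}$ consists of the functions $u\in W^{1,1}$ such that $B(|u|)+B(|\nabla u|)$ is integrable. A weak solution of the Dirichlet problem is a function $u\in W^{1,B}_0(\Omega,\R^N)$ such that
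\[
\int_\Omega A(\nabla u):\nabla\vp=\int_\Omega f\cdot\vp
\]
for every bounded $\vp$ in the same space. For the Neumann problem, $W^{1,B}$ replaces $W^{1,B}_0$. If $f\in L^{n,1}$, with zero mean in the Neumann case, these are the solutions of \cite{CM1}. The Lorentz norm is $\|g\|_{L^{m,1}}=\int_0^\infty g^*(s)s^{1/m-1}ds$, where $g^*$ is the decreasing rearrangement of $g$.

Three local configurations will be treated together. In the boundary cases (D) and (N), for Dirichlet and Neumann, $\C_r=\{|x'|<r,\ 0<x_n<r\}$. In the interior case (I), $\C_r=\{|x'|<r,\ |x_n|<r\}$.

A \emph{frame} is an $L$-Lipschitz function $\psi$ on $\R^{n-1}$. In case (I) all frames are zero. We set
\[
D_\psi u=\big(\partial_1u-\partial_1\psi\,\partial_nu,\ \dots,\ \partial_{n-1}u-\partial_{n-1}\psi\,\partial_nu,\ \partial_nu\big).
\]
This is the gradient in the \emph{unflattened variables} $(x',x_n+\psi(x'))$. The change of variables preserves Lebesgue measure.

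A function in $W^{1,1}(\C_r,\R^N)$ is called \emph{admissible} if, in case (D), it vanishes on $\{x_n=0\}$. There is no restriction in the other cases. A \emph{test function} is an admissible function that vanishes on $\partial\C_r\setminus\{x_n=0\}$. Cut-off functions are required to vanish only near this part of $\partial\C_r$. After flattening, $u$ is an admissible function in $W^{1,B}$, and
\begin{equation}\label{loc}
\int_{\C_r}A(D_\psi u):D_\psi\vp=\int_{\C_r}f\cdot\vp
\end{equation}
for all bounded test functions $\vp\in W^{1,B}$. If $f=0$ we speak of a \emph{$\psi$-solution}. The \emph{$\psi$-replacement} of an admissible $U\in W^{1,B}(\C_r)$ is the $\psi$-solution $v$ for which $v-U$ is a test function. It minimizes $\int B(|D_\psi v|)$ under this constraint.

\section{The function $a$}

Given $r,t_0>0$, we may replace $u$, $f$, $\psi$, $a$ with
\[
u(r\,\cdot)/(rt_0),\qquad rf(r\,\cdot)/b(t_0),\qquad\psi(r\,\cdot)/r,\qquad a(t_0\,\cdot)/a(t_0).
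\]
This preserves \eqref{loc}, $L$, $i_a$, $s_a$ and the modulus in \eqref{uc}, and divides $A(D_\psi u)$ by $b(t_0)$. We call this operation \emph{normalization}, and assume from now on that $a(1)=1$. The symbols $\lesssim$ and $\approx$ hide constants depending on $n,N,i_a,s_a,L$, and on any bound $C_0$ named in the statement at hand. Set
\[
p_0=2+\min\{i_a,0\},\qquad p_1=2+\max\{s_a,0\},\qquad\sigma=\frac{p_0-1}{p_1},\qquad P=2+\frac1\sigma .
\]
Then $b(t)t^{1-p_0}$ is non-decreasing, $b(t)t^{1-p_1}$ is non-increasing, and $B(t)\approx tb(t)$. In particular,
\begin{equation}\label{big}
(t+b(t))^{1+\sigma}\lesssim B(t)\qquad\text{for }t\ge1 .
\end{equation}
Define
\[
V(\xi)=\sqrt{a(|\xi|)}\,\xi,\qquad E(\xi,\eta)=(A(\xi)-A(\eta)):(\xi-\eta),\qquad\Phi(t,r)=\frac{r^2}{a(t+b^{-1}(r))}.
\]
The following inequalities are standard, see \cite{DE}:
\begin{gather}
E(\xi,\eta)\approx|V(\xi)-V(\eta)|^2\approx a(|\xi|+|\eta|)|\xi-\eta|^2\approx\Phi\big(|\xi|,|A(\xi)-A(\eta)|\big),\label{E}\\
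|A(\xi)-A(\eta)|\approx a(|\xi|+|\eta|)|\xi-\eta|,\label{Adiff}\\
r|\xi-\eta|\le\ve E(\xi,\eta)+C_\ve\Phi(|\xi|,r)\qquad\text{for }r\ge0,\ \ve>0.\label{young}
\end{gather}
Here $\Phi(t,\cdot)$ is equivalent to an increasing doubling function, uniformly in $t$. If $\min\{|\xi|,|\eta|\}\le C_0$ and $y=|\xi-\eta|$, then \eqref{E} and \eqref{Adiff} give
\begin{equation}\label{pow}
E(\xi,\eta)\gtrsim\min\{y^{p_0},y^{p_1}\},\qquad|A(\xi)-A(\eta)|\lesssim y^{p_0-1}+y^{p_1-1}.
\end{equation}
Since $1/a(t)\lesssim t$ for $t\ge1/2$, and $1/a(t)\lesssim b(t)^{\sigma-1}$ for $t\le2$, we also have
\begin{equation}\label{Phi}
\Phi(t,r)\lesssim r^{1+\sigma}\mathbf 1_{\{t<1/2\}}+tr^2+r^P .
\end{equation}

Let $\psi,\phi$ be frames and $\gamma=|\nabla\psi-\nabla\phi|$. Then $|D_\psi U|\approx|\nabla U|$ and $|D_\psi U-D_\phi U|\le\gamma|\nabla U|$. Therefore
\begin{equation}\label{frame}
\begin{gathered}
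|A(D_\psi U)-A(D_\phi U)|\lesssim\gamma\,b(|\nabla U|),\qquad E(D_\psi U,D_\phi U)\lesssim\gamma^2B(|\nabla U|),\\
A(D_\psi U):D_\psi\vp=(A(D_\phi U)+F):D_\phi\vp\quad\text{with }|F|\lesssim\gamma\,b(|\nabla U|),
\end{gathered}
\end{equation}
where $F$ does not depend on $\vp$.

\begin{lemma}\label{repl}
Let $\frac1{16}\le r\le1$. All integrals below are over $\C_r$.

(i) If $\int B(|\xi|)+B(|\eta|)\le C_0$ and $\int E(\xi,\eta)\le X$, then
\begin{equation}\label{conv}
\int|A(\xi)-A(\eta)|\lesssim X^{1/2}+X^\sigma|\{|\xi|<1/2\}|^{1-\sigma}.
\end{equation}

(ii) Let $U$ be admissible, with $\int B(|\nabla U|)\le C_0$ and $\int A(D_\psi U):D_\psi\vp=\int F:D_\psi\vp$ for all test functions $\vp\in W^{1,B}$. Let $v$ be its $\phi$-replacement. Then \eqref{conv} holds with $\xi=D_\psi U$, $\eta=D_\phi v$ and
\[
X=\int|\nabla\psi-\nabla\phi|^2B(|\nabla U|)+\Phi(|D_\psi U|,|F|).
\]
\end{lemma}

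\begin{proof}
(i) Where $|\xi|\ge1/2$, we have $|A(\xi)-A(\eta)|^2\lesssim(B(|\xi|)+B(|\eta|))E(\xi,\eta)$. Elsewhere $|A(\xi)-A(\eta)|\lesssim E^\sigma+E$, by \eqref{pow}. Apply H\"older's inequality, and note that $\int E\lesssim1$.

(ii) Write the system for $U$ in the frame $\phi$ by \eqref{frame}, subtract that for $v$, and test with $U-v$. By \eqref{young}, $\int E(D_\phi U,D_\phi v)\lesssim X$. Hence $\int E(\xi,\eta)\lesssim X$, by \eqref{E} and \eqref{frame}, and (i) applies.
\end{proof}

\section{Fundamental inequalities}

\subsection{The homogeneous system}

We first recall the higher integrability of the gradient.

\begin{lemma}\label{gehring}
There is $\sigma_1>0$ with the following property. Let $U\in W^{1,B}(\C_1)$ be admissible, and $\int A(D_\psi U):D_\psi\vp=\int F:D_\psi\vp$ for all test functions $\vp\in W^{1,B}$. If $\int_{\C_1}b(|\nabla U|)+|F|^{2P}\le C_0$, then $\int_{\C_{1/2}}B(|\nabla U|)^{1+\sigma_1}\lesssim1$.
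\end{lemma}

\begin{proof}
Reflect $U$, oddly in case (D) and evenly in case (N). The Caccioppoli inequality and the Sobolev--Poincar\'e inequality of \cite[Theorem 7]{DE} give, for some $\theta<1$ and all small balls,
\[
\fint_{B_t(x)}B(|\nabla U|)\lesssim\Big(\fint_{B_{2t}(x)}B(|\nabla U|)^\theta\Big)^{1/\theta}+\fint_{B_{2t}(x)}(1+|F|^P).
\]
Gehring's lemma applies, and the exponent on the right can be lowered at will \cite[Chapter 6]{Gi}. It remains to note that $B^{1-1/p_0}\lesssim1+b$.
\end{proof}

The next lemma is a weak form, for general $a$, of the subsolution property used in \cite{BL}. It is closely related to the differential inequality of \cite{CM1}.

\begin{lemma}\label{sub}
Let $\phi$ be a convex frame and $v$ a $\phi$-solution in $\C_1$. Then $G=B(|D_\phi v|)$ and $V=V(D_\phi v)$ belong to $L^\infty\cap W^{1,2}(\C_r)$ for $r<1$. Moreover,
\begin{equation}\label{subineq}
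\int MD_\phi G\cdot D_\phi\eta+c\int\eta|\nabla V|^2\le0
\end{equation}
for every Lipschitz cut-off function $\eta\ge0$. Here $c\approx1$, and $M(x)$ is a symmetric matrix with eigenvalues in $[p_0-1,p_1-1]$.
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is smooth, and that $a$ is replaced with $a_T(t)=a(\min\{\max\{t,1/T\},T\})$ for some $T>1$. We use the unflattened variables. The field $A$ is now Lipschitz and strongly monotone. By difference quotients, $v\in W^{2,2}$ locally up to the graph of $\phi$ (see \cite[Theorem 8.2]{BF} and \cite[Section 6]{CM1}). On the graph, each $\nabla v^\alpha$ is normal in case (D) and tangential in case (N).

Let $X,Y\in W^{1,2}$ be vector fields, with $Y$ vanishing near the rest of the boundary. By polarization of \cite[Theorem 3.1.1.1]{Gr}, the integral of $\dv X\dv Y-\sum\partial_jX_i\,\partial_iY_j$ equals the boundary integral of $\mathcal B(X,Y)$ if both fields are tangential, and of $({\rm tr}\,\mathcal B)\,X\cdot Y$ if both are normal. Here $\mathcal B\ge0$ is the second fundamental form. Let $t=|\nabla v|$, and take $X=a(t)\nabla v^\alpha$ and $Y=\eta\nabla v^\alpha$. Since $\dv X=0$,
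\begin{equation}\label{gris}
\sum_{\alpha,i,j}\int\partial_j\big(a(t)\partial_iv^\alpha\big)\,\partial_i\big(\eta\,\partial_jv^\alpha\big)\le0
\end{equation}
whenever $\eta\ge0$ vanishes near the rest of the boundary and $\eta\nabla v\in W^{1,2}$.

Choose $\eta=\zeta^2(1-k/t)_+$, with $\zeta$ a cut-off function and $k\ge T$. As $|\nabla t|\le|\nabla^2v|$, we get $\int\zeta^2|\nabla(t-k)_+|^2\le4\int|\nabla\zeta|^2(t-k)_+^2$. By De Giorgi's theorem, $t$ is locally bounded up to the graph. For Lipschitz $\eta$, the sum of the integrands in \eqref{gris} is
\[
M\nabla G\cdot\nabla\eta+\eta\,a(t)\big(|\nabla^2v|^2+\kappa(t)|\nabla t|^2\big),\qquad M=I+\kappa(t)\,t^{-2}(\nabla v)^T\nabla v,
\]
with $M=I$ where $t=0$. The second term is at least $(p_0-1)\eta\,a(t)|\nabla^2v|^2\gtrsim\eta|\nabla V|^2$. This proves \eqref{subineq}.

In the general case, take smooth convex frames $\phi_j$ with $\nabla\phi_j\to\nabla\phi$ a.e., admissible Lipschitz functions $g_j\to v$ in $W^{1,B}(\C_1)$, and $T_j\ge j+\|D_{\phi_j}g_j\|_\infty$. Let $v_j$ be the $\phi_j$-replacement of $g_j$ for the coefficient $a_{T_j}$, and let $G_j,V_j,M_j$ be the corresponding quantities. By minimality, $\limsup\int G_j\le\int B(|D_\phi v|)$, and $v_j$ is bounded in $W^{1,p_0}(\C_1)$.

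By \eqref{subineq}, and the local maximum and Caccioppoli estimates for subsolutions, $G_j$ and $V_j$ are bounded in $L^\infty\cap W^{1,2}(\C_r)$ for $r<1$. Thus, along a subsequence, $D_{\phi_j}v_j$ converges a.e. The limit of $v_j$ has the boundary values of $v$ and, by Fatou's lemma, no larger energy. Hence it equals $v$. On $\{\nabla v\ne0\}$ we have $M_j\to M$ a.e. On $\{\nabla v=0\}$ we have $|\nabla G_j|\lesssim G_j^{1/2}|\nabla V_j|\to0$ in $L^1(\C_r)$. Therefore \eqref{subineq} passes to the limit.
\end{proof}

\begin{lemma}\label{level}
Let $\phi$ and $v$ be as in Lemma \ref{sub}. Set $g=b(|D_\phi v|)$, $\mu_0=\sup_{\C_{1/2}}g$ and $\mu_1=\sup_{\C_{1/8}}g$.

(i) $\mu_0\le\lambda+C\fint_{\C_1}(g-\lambda)_+$ for every $\lambda\ge0$.

(ii) There is a matrix $Q$ such that $b(|Q|)=\mu_1$ and
\[
\frac{\mu_1}{|Q|^2}\fint_{\C_{1/8}}|D_\phi v-Q|^2\le C(\mu_0-\mu_1),
\]
the left-hand side being $0$ if $Q=0$.
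\end{lemma}

\begin{proof}
After an even reflection, $G$ is a subsolution of a uniformly elliptic equation. So the local maximum estimate, with any positive exponent, and the weak Harnack inequality are available \cite[Chapter 8]{GT}.

(i) Normalize so that $\lambda+\fint(g-\lambda)_+=1$. Since $G^{1-1/p_0}\lesssim1+g$, we get $g\le C$ in $\C_{3/4}$. This settles the case $\lambda\le1/2$. If $\lambda>1/2$, apply the local maximum estimate to $(G-B(b^{-1}(\lambda)))_+$, and note that $G$ is a bi-Lipschitz function of $g$ on $[1/2,C]$.

(ii) If $\mu_1\le\mu_0/2$, any $Q$ with $b(|Q|)=\mu_1$ will do. Otherwise normalize so that $\mu_0=1$. Then $y=B(1)-G\approx1-g$ is a nonnegative supersolution in $\C_{1/2}$. With $\ve=1/n$,
\[
\|y\|_{L^{1+\ve}(\C_{3/8})}\lesssim\inf_{\C_{1/8}}y\approx1-\mu_1,\qquad\int_{\C_{1/4}}y^{-1-\ve}|\nabla y|^2\lesssim\int_{\C_{3/8}}y^{1-\ve}.
\]
By the Schwarz inequality, $\int_{\C_{1/4}}|\nabla y|\lesssim1-\mu_1$. Then \eqref{subineq} gives $\int_{\C_{1/8}}|\nabla V|^2\lesssim1-\mu_1$.

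Let $V_1=\sup_{\C_{1/8}}|V|$. We have $\int_{\C_{1/8}}(V_1-|V|)^2\lesssim\int_{\C_{1/8}}y\lesssim1-\mu_1$. Choose $Q$ so that $V(Q)$ has modulus $V_1$ and the direction of the mean of $V$ over $\C_{1/8}$. By the Poincar\'e inequality, $\int_{\C_{1/8}}|V-V(Q)|^2\lesssim1-\mu_1$. Now use \eqref{E}.
\end{proof}

\subsection{The linearized system}

Let $Q$ be a matrix with columns $Q_1,\dots,Q_n$, and let $\zeta\in\R^{n-1}$. Set
\[
\iota(Q,\zeta)=\sum_{i<n}|Q_i+\zeta_iQ_n|\quad\text{in case (D)},\qquad\iota(Q,\zeta)=\Big|\sum_{i<n}\zeta_iQ_i-Q_n\Big|\quad\text{in case (N)},
\]
and $\iota=0$ in case (I). The identity $\iota(Q,\nabla\phi)=0$ says that an affine map with gradient $Q$ is compatible with the boundary condition on the graph of $\phi$. Convexity makes approximate compatibility uniform.

\begin{lemma}\label{compat}
For every $\delta>0$ there is $s_0>0$ with the following property. If $\phi$ is a convex frame, $v$ is a $\phi$-solution in $\C_1$, $|D_\phi v|\le|Q|=1$ and $\fint_{\C_1}|D_\phi v-Q|^2\le s_0$, then $\iota(Q,\nabla\phi)\le\delta$ a.e. in $\{|x'|<1/2\}$.
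\end{lemma}

\begin{proof}
Otherwise, there are counterexamples $a_j,\phi_j,v_j,Q^j$ with $s_0\to0$. We may assume that $Q^j\to Q$ and $\phi_j\to\phi$ locally uniformly. By convexity, $\nabla\phi_j\to\nabla\phi$ a.e.

In case (N), \eqref{Adiff} gives $\int Q:D_\phi\vp=0$ for every Lipschitz test function. This integral equals $\int\vp(x',0)\cdot(\sum_{i<n}\partial_i\phi\,Q_i-Q_n)\,dx'$. In case (D), a subsequence of $v_j$ converges to a function $v$ with $D_\phi v=Q$ and $v(x',0)=0$. Hence $v=x_nQ_n$ and $Q_i+\partial_i\phi\,Q_n=0$. In both cases $\iota(Q,\nabla\phi)=0$ a.e. in $\{|x'|<1\}$.

The zero set of $\iota(Q,\cdot)$ is an affine subspace. So it contains every subgradient of $\phi$ at every point of this ball. But any limit of vectors $\nabla\phi_j(x_j')$ with $|x'_j|<1/2$ is such a subgradient. This is a contradiction.
\end{proof}

\begin{lemma}\label{linear}
For every $\ell\in(2,\infty)$ there are $\delta_0>0$ and $C$ with the following property. Let $\phi$ be a convex frame, $|Q|=1$, and $\iota(Q,\nabla\phi)\le\delta_0$ a.e. in $\{|x'|<1\}$. Let $\A_Q\xi=\xi+\kappa_0(Q:\xi)Q$, where $\kappa_0\in[i_a,s_a]$, and let $\A(x)$ be measurable, with $|\A-\A_Q|\le\delta_0$. If $z\in W^{1,2}(\C_1)$ is admissible and $\int\A D_\phi z:D_\phi\vp=\int F:D_\phi\vp$ for all test functions $\vp\in W^{1,2}$, then
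\[
\|\nabla z\|_{L^\ell(\C_{1/2})}\le C\big(\|\nabla z\|_{L^1(\C_1)}+\|F\|_{L^\infty(\C_1)}\big).
\]
\end{lemma}

\begin{proof}
By the usual covering and interpolation argument, it suffices to prove this with $\|\nabla z\|_{L^2(\C_1)}$ on the right. In case (I) it is the classical $L^\ell$ estimate for small bounded perturbations of a system with constant coefficients. Consider the boundary cases, and let $\ve=1/(2\ell)$.

Suppose first that $\iota(Q,\nabla\phi)=0$, $\A=\A_Q$ and $F=0$. We claim that
\begin{equation}\label{morrey}
\fint_{\C_t}|\nabla z|^2\le Ct^{-\ve}\fint_{\C_1}|\nabla z|^2\qquad\text{for }0<t<1 .
\end{equation}
In case (D) the function $\phi$ is affine, and $\nabla z$ is bounded by the classical theory in a half-space.

In case (N) use the unflattened variables. The rows $q^\alpha$ of $Q$ are everywhere tangent to the graph, so the domain is locally invariant under translations along them. By difference quotients, each $\partial_{q^\alpha}z$ is locally in $W^{1,2}$ and solves the same problem. Test the system for $\partial_{q^\alpha}z$ with $\eta$ times the $\alpha$-th unit vector of $\R^N$, and sum over $\alpha$. The function $h=Q:\nabla z=\sum_\alpha\partial_{q^\alpha}z^\alpha$ is found to satisfy
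\[
\int(I+\kappa_0Q^TQ)\nabla h\cdot\nabla\eta=0
\]
for all cut-off functions $\eta$. This scalar equation is uniformly elliptic, whence $\|h\|_{L^\infty(\C_{1/2})}\lesssim\|\nabla z\|_{L^2(\C_1)}$. Now $\int\nabla z:\nabla\vp=-\kappa_0\int h\,Q:\nabla\vp$. Compare $z$ in $\C_t$ with its $\phi$-replacement for $a=1$, whose gradient is bounded by Lemma \ref{level}(i). We get
\[
\int_{\C_{t'}}|\nabla z|^2\lesssim(t'/t)^n\int_{\C_t}|\nabla z|^2+t^n\|h\|^2_{L^\infty(\C_{1/2})}\qquad\text{for }t'<t\le1/2 .
\]
Campanato's iteration lemma yields \eqref{morrey}.

Fix $\theta\in(0,1/2)$ with $C\theta^{-\ve}<\theta^{-2\ve}$, where $C$ is as in \eqref{morrey}. In the general case set $Y(t)=\max\{\fint_{\C_t}|\nabla z|^2,\ \delta_0^{-2}\|F\|_\infty^2\}$. We claim that $Y(\theta)\le\theta^{-2\ve}Y(1)$ if $\delta_0$ is small. If not, take counterexamples with $\delta_0\to0$ and $Y(1)=1$. Along a subsequence $Q$ and $\kappa_0$ converge, and $\nabla\phi$ converges a.e. by convexity. Up to constants in case (N), the solutions converge weakly in $W^{1,2}(\C_1)$. Testing with a cut-off function times their difference from the limit shows that the convergence is strong in $W^{1,2}(\C_{1/2})$. The limit satisfies \eqref{morrey}, a contradiction.

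The hypotheses are invariant under scaling and horizontal translation. By iteration, the mean of $|\nabla z|^2$ over the cylinder of radius $t\le1/4$ at any point $(x',0)$ with $|x'|\le1/2$ is at most $Ct^{-2\ve}Y(1)$. Apply the interior estimate, in the unflattened variables, on a ball of radius comparable to $x_n$ about each $x\in\C_{1/2}$. The mean of $|\nabla z|^\ell$ on such a ball is at most $Cx_n^{-\ve\ell}Y(1)^{\ell/2}$. Since $\ve\ell<1$, a Whitney covering completes the proof.
\end{proof}

\subsection{Truncations}

We set $n'=n/(n-1)$. The first lemma is a variant of the estimates of \cite{BBG}.

\begin{lemma}\label{layers}
There are $q_1\in(1,1+\sigma]$ and $\sigma_2>0$ with the following property. Let $O$ be a bounded Lipschitz domain, $0\le y\in W^{1,1}(O)$, and $|\nabla y|\le C_0h$. Assume that $|\{y>1\}|\le|O|/2$, and that $\E(S):=\int_{\{1<y\le S\}}B(h)\le C_0S$ for $S\ge1$. Then, with $C$ depending also on $O$,
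\[
\int_{\{S<y\le2S\}}b(h)^{q_1}\le CS^{-1-\sigma_2}\E(2S)\qquad\text{for }S\ge2 .
\]
\end{lemma}

\begin{proof}
Let $\mu(S)=|\{y>S\}|$ and $z=(\min\{y,S\}-S/2)_+$. If $\mu(S/2)\le\delta^n$, the inequalities of H\"older, Sobolev and Young give
\[
\int B(z/\delta)\le\delta\|B(z/\delta)\|_{n'}\le C\int b(z/\delta)|\nabla z|\le\tfrac12\int B(z/\delta)+C\E(S).
\]
Hence $\mu(S)B(S/\delta)\le C\E(S)$. The choice $\delta^n=|O|$ shows that $\mu(S)\le CS^{1-p_0}$. We may therefore take $\delta=CS^{(1-p_0)/n}$, and obtain $\mu(S)B(t)\le C\E(S)$ for $t=S^{1+(p_0-1)/n}$.

If $(q_1-1)(p_1-1)\le1$, then $b(h)^{q_1}\lesssim t^{(q_1-1)(p_1-1)-1}(B(t)+B(h))$. Integrate over $\{S<y\le2S\}$, and choose $q_1$ close to $1$.
\end{proof}

The next lemma shows that, if $u$ is at distance $s$ from a Lipschitz solution, then the part of $u$ that cannot be linearized is of higher order in $s$.

\begin{lemma}\label{trunc}
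Let $u$ satisfy \eqref{loc} in $\C_1$, and write $D=D_\psi$. Let $v$ be admissible, with $\int A(Dv):D\vp=\int F:D\vp$ for all test functions, and $|Dv|+|F|\le C_0$, where $C_0\ge1$. Assume that
\[
\|f\|_1+\|F\|_2+\int_{\C_1}|A(Du)-A(Dv)|+\int_{\C_1}\min\{|Du-Dv|,1\}\le s .
\]
There are $q>1$ and $\beta>0$ such that the following holds if $s$ is small enough.

(i) For some $c\in\R^N$, with $c=0$ in case (D), the function $w=u-v-c$ satisfies
\[
|\C_{3/4}\cap\{|w|>t\}|\lesssim(s/t)^{n'}\ \ \text{if }t\le1,\qquad\int_{\C_{3/4}\cap\{|w|\le t\}}E(Du,Dv)\lesssim ts\ \ \text{if }t\ge1 .
\]

(ii) There are an admissible function $\hat w$ in $\C_{1/2}$, with $|\nabla\hat w|\lesssim1$, and a set $H\subset\C_{1/2}$ such that
\[
\nabla\hat w=\nabla u-\nabla v\ \text{ and }\ |\nabla\hat w|\lesssim s^\beta\ \text{ a.e. in }\C_{1/2}\setminus H,\qquad\|1+b(|Du|)\|_{L^q(H)}\lesssim s^{1+\beta}.
\]
\end{lemma}

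\begin{proof}
For now let $c$ be arbitrary, except in case (D). Write $E=E(Du,Dv)$, $\Delta=A(Du)-A(Dv)$ and $h=\min\{|Dw|,1\}$. Given $t>0$, define $\Theta$ by $\Theta(0)=0$ and $\Theta'(r)=\min\{1,t/r\}^{1+\sigma}$. Set $\theta(r)=\Theta(r)/r$ and $T_t(w)=\theta(|w|)w$. Then $|T_t|\lesssim t$, $\Theta'\le\theta\le1$ and $\theta^{1+\sigma}\lesssim\Theta'$. Moreover,
\[
DT_t(w)=\Theta'Dw+(\theta-\Theta')\Pi Dw,
\]
where $\Pi$ is the orthogonal projection onto $w^\perp$. The last term vanishes where $|w|\le t$. We claim that, for every $\ve>0$,
\begin{equation}\label{star}
\theta\big[(\Delta:\Pi Dw)_-+|Dw|\big]\le\ve\,\Theta'E+C_\ve h .
\end{equation}
Where $|Du|\le2C_0$, the left-hand side is $\lesssim h$. Elsewhere $h=1$ and $E\approx B(|Du|)$. Since $Du:\Pi Du\ge0$, the bracket is then $\lesssim|Du|+b(|Du|)\lesssim E^{1/(1+\sigma)}$, by \eqref{big}. Young's inequality gives \eqref{star}.

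Subtract the systems for $u$ and $v$, and test with $\eta T_t(w)$, where $\eta$ is a cut-off function. The terms containing $f$ or $D\eta$ are $\lesssim ts$. On $\{|w|\le t\}$ use $|F||Dw|\le\ve E+C_\ve|F|^{1+\sigma}$, which follows from \eqref{pow}. On $\{|w|>t\}$ use \eqref{star}, both for the term with $\Pi$ and for the term with $F$. We obtain
\begin{equation}\label{cacc}
\int\eta\,\Theta'E\lesssim ts+s^{1+\sigma}+\int_{\{|w|>t\}}\eta h .
\end{equation}
This proves the second estimate in (i). For $t=1$, \eqref{cacc} and \eqref{star} give $\int_{\C_{3/4}}|\nabla T_1(w)|\lesssim s$.

In cases (N) and (I), choose $c$ so that $\int_{\C_{3/4}}T_1(w)=0$. A minimizer of the coercive function $c\mapsto\int_{\C_{3/4}}\int_0^{|u-v-c|}\Theta(r)\,dr\,dx$, with $t=1$, has this property. In all cases the Sobolev inequality yields $\|T_1(w)\|_{L^{n'}(\C_{3/4})}\lesssim s$. This completes (i).

To prove (ii), let $\alpha=\min\{\sigma,1/(2n)\}$ and $t=s^\alpha$, so that $(s/t)^{n'}\le s^{1+\alpha}$. By (i), and by \eqref{cacc} with $2t$ in place of $t$ and $\eta$ supported in $\C_{3/4}$,
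\begin{equation}\label{super}
|\C_{3/4}\cap\{|w|>t\}|+\int_{\C_{1/2}\cap\{|w|\le2t\}}E\lesssim s^{1+\alpha}.
\end{equation}
Fix a Lipschitz function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\tilde w=\chi(|w|/t)w$. Then $|\nabla\tilde w|\lesssim|Dw|\mathbf 1_{\{|w|\le2t\}}$, so the integral of $|\nabla\tilde w|$ over $\C_{1/2}\cap\{|\nabla\tilde w|>1\}$ is $\lesssim s^{1+\alpha}$.

Let $\hat w$ be the Lipschitz truncation of $\tilde w$. That is, $\hat w$ is a Lipschitz extension of $\tilde w$ from the set where the maximal function of $|\nabla\tilde w|\mathbf 1_{\C_{1/2}}$ is at most $2$, together with $\{x_n=0\}$ in case (D). Then $|\nabla\hat w|\lesssim1$ and $|\{\hat w\ne\tilde w\}|\lesssim s^{1+\alpha}$. Let $H$ be the subset of $\C_{1/2}$ where $|w|>t$, or $|Dw|>s^{\alpha/(2p_1)}$, or $\hat w\ne\tilde w$. By \eqref{super} and \eqref{pow}, $|H|\lesssim s^{1+\alpha/2}$.

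Next, $B(1+|Du|)\lesssim1+E$. By (i), Lemma \ref{layers} applies in $\C_{3/4}$ to $|w|$ and $1+|Du|$, with $\E(S)\lesssim Ss$. Summing over dyadic layers bounds the integral of $b(1+|Du|)^{q_1}$ over $\C_{3/4}\cap\{|w|>2\}$ by $Cs$. On $H\cap\{|w|\le2\}$ the same bound follows from \eqref{big} and (i). By H\"older's inequality, for $1<q<q_1$,
\[
\int_H(1+b(|Du|))^q\lesssim s^{q/q_1}|H|^{1-q/q_1}\lesssim s^{1+\frac\alpha2(1-q/q_1)}.
\]
The last exponent exceeds $q$ if $q$ is close to $1$. Thus (ii) holds for small $\beta$.
\end{proof}

The following approximation lemma is a version, up to the boundary and for every $a$ satisfying \eqref{ind}, of the measure data $p$-harmonic approximation of \cite{KM3}.

\begin{lemma}\label{approx}
There is $c_0>0$ such that for every $\ve>0$ there is $\delta>0$ with the following property. Let $u$ satisfy \eqref{loc} in $\C_1$, and let $\phi$ be a frame. If $\int_{\C_1}b(|D_\psi u|)\le c_0$ and $\|f\|_1+\|\nabla\psi-\nabla\phi\|_2\le\delta$, then some $\phi$-solution $v$ in $\C_{1/4}$ satisfies $\int_{\C_{1/4}}|A(D_\psi u)-A(D_\phi v)|\le\ve$.
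\end{lemma}

\begin{proof}
Write $D=D_\psi$. For small $c_0$ and $\delta$, Lemma \ref{trunc}(i) applies with $v=0$. It gives $w=u-c$ such that $|\C_{3/4}\cap\{|w|>1\}|\le|\C_{1/2}|/2$, and
\[
\E_r(S):=\int_{\C_r\cap\{|w|\le S\}}B(1+|Du|)\lesssim S\qquad\text{for }S\ge1,\ \tfrac12\le r\le\tfrac34 .
\]
Let $1/2\le r<r'\le3/4$. Test \eqref{loc} with $\min\{1,S/|w|\}w$ times a cut-off function. The term with the projection $\Pi$ is nonnegative, so
\[
\E_r(S)\lesssim1+S\delta+\frac1{r'-r}\int_{\C_{r'}}\min\{|w|,S\}\,b(|Du|).
\]
Suppose that $\E_{r'}(S)\lesssim S^\nu+S\delta$ for all $S\ge1$ and some $\nu\in[0,1]$. Split the last integral into dyadic layers and use Lemma \ref{layers}. We get $\E_r(S)\lesssim(r'-r)^{-1}(S^{(\nu-\sigma_2/2)_+}+S\delta)$. Starting from $\nu=1$, finitely many steps lead to
\[
\E_{1/2}(S)\lesssim1+S\delta .
\]
Hence there is $S\in[\delta^{-1/4},\delta^{-1/2}]$ for which the layer $\Sigma=\C_{1/2}\cap\{S<|w|\le2S\}$ satisfies
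\[
\mathcal L:=\int_\Sigma B(1+|Du|)\lesssim1/\log(1/\delta).
\]

Set $\tilde u=\chi(|w|/S)w$, with $\chi$ as in the previous proof. Then $\int_{\C_{1/2}}B(|D\tilde u|)\lesssim1$, and $\int_{\C_{1/2}}|A(Du)-A(D\tilde u)|\lesssim S^{-\sigma_2}$ by Lemma \ref{layers}. Let $\tilde v$ be the $\psi$-replacement of $\tilde u$ in $\C_{1/2}$. Projection onto a ball of $\R^N$ does not increase the energy, so $|\tilde v|\le2S$.

Put $\vp=\tilde u-\tilde v$, and test \eqref{loc} with $\chi(|w|/S)\vp$. Since $|A(D\tilde u)-\chi(|w|/S)A(Du)|\lesssim b(|Du|)\mathbf 1_\Sigma$, we get
\[
\int_{\C_{1/2}}E(D\tilde u,D\tilde v)\lesssim S\delta+\mathcal L+\int_\Sigma b(|Du|)|D\vp| .
\]
As $\int B(|D\vp|)\lesssim1$, Young's inequality shows that the right-hand side tends to $0$ with $\delta$, uniformly in $u$. By Lemma \ref{repl}(i), so does $\int_{\C_{1/2}}|A(D\tilde u)-A(D\tilde v)|$.

Finally, $\int_{\C_{1/4}}|\nabla\psi-\nabla\phi|^2B(|\nabla\tilde v|)\to0$ by Lemma \ref{gehring}. By Lemma \ref{repl}(ii), the $\phi$-replacement of $\tilde v$ in $\C_{1/4}$ has the required property.
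\end{proof}

\section{Proof of the main results}

We prove Theorems \ref{th:lip} and \ref{th:gen} together. For Theorem \ref{th:lip}, let $k=1$ and $\rho=2$. For Theorem \ref{th:gen}, let
\[
k=\frac{2Pn}{2P+n},\qquad\rho=2+\frac2{\sigma_1}.
\]
Let $u$ satisfy \eqref{loc} in $\C_r$. A \emph{model} in $\C_r$ is a triple $(\phi,v,Q)$, where $\phi$ is a convex frame, $v$ is a $\phi$-solution in $\C_r$, and $Q$ is a matrix with $|D_\phi v|\le|Q|$ a.e. We attach to it the numbers
\[
\lambda=b(|Q|),\qquad e=\fint_{\C_r}|A(D_\psi u)-A(D_\phi v)|,\qquad\tau=\frac\lambda{|Q|^2}\fint_{\C_r}|D_\phi v-Q|^2,
\]
with $\tau=0$ if $Q=0$. Note that $\tau\le4\lambda$ and $\fint_{\C_r}b(|D_\psi u|)\le\lambda+e$.

The central point is a comparison estimate that is linear in the datum.

\begin{proposition}\label{comp}
Let $(\phi,v,Q)$ be a model in $\C_1$, and let $\phi'$ be a convex frame. Set
\[
\gamma=|\nabla\psi-\nabla\phi|+|\nabla\psi-\nabla\phi'|,\qquad m=\|f\|_{L^k(\C_1)}+(\lambda+e)\|\gamma\|_{L^\rho(\C_1)}.
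\]
For every $\ve>0$ there is a $\phi'$-solution $v'$ in $\C_{1/16}$ such that
\begin{equation}\label{compest}
\int_{\C_{1/16}}|A(D_\psi u)-A(D_{\phi'}v')|\le\ve(e+\tau)+C_\ve m .
\end{equation}
The constant $C_\ve$ depends only on $\ve,n,N,i_a,s_a,L$ and, when $k=1$, on the modulus in \eqref{uc}.
\end{proposition}

\begin{proof}
Let $s=e+\tau$, and denote the left-hand side of \eqref{compest} by $\mathcal I$.

\medskip\noindent{\bf Step 1.} \emph{Reductions.}
We can always achieve $\mathcal I\lesssim s+m$. If $\lambda=0$, take $v'=0$. Otherwise normalize so that $|Q|=1$, and let $v'$ be the $\phi'$-replacement of $v$. Since $|\{|D_\phi v|<1/2\}|\lesssim\tau$, Lemma \ref{repl}(ii) gives $\mathcal I\lesssim e+\|\gamma\|_2+\tau$. It therefore suffices to find $\delta\in(0,1)$ such that $m\le\delta s$ allows $\mathcal I\le\ve s$.

In Steps 2 and 3 we do this when $s\le s_0\lambda$, for some $s_0>0$ depending on $\ve$. If instead $s>s_0\lambda$, then $s/4\le\lambda+e\le(1+1/s_0)s$. Normalize so that $(\lambda+e)|\C_1|=c_0$. Then $\|f\|_1+\|\gamma\|_2\lesssim\delta$, and Lemma \ref{approx} gives the conclusion for small $\delta$.

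From now on we may thus assume that
\[
|Q|=\lambda=1,\qquad s\le s_0,\qquad\|f\|_k+\|\gamma\|_\rho\le\delta s .
\]

\medskip\noindent{\bf Step 2.} \emph{The case $k=1$, under \eqref{uc}.}
Write $D=D_\phi$. Outside the set $\{|Dv|<1/2\}$, whose measure is $\lesssim s$, we have $\min\{|D_\psi u-Dv|,1\}\lesssim|A(D_\psi u)-A(Dv)|$. Hence, by \eqref{frame}, Lemma \ref{trunc} applies with $Cs$ in place of $s$. Let $\hat w$, $H$, $q$, $\beta$ be as in that lemma. Note that $\|\nabla\hat w\|_{L^1(\C_{1/2})}\lesssim s$.

Decreasing $q$, we may assume that $\beta(p_0-1)+1/q>1$. Fix $\ell>\max\{q',P,n\}$, and let $\delta_0$ be given by Lemma \ref{linear}. By Lemma \ref{compat}, $\iota(Q,\nabla\phi)\le\delta_0$ in $\{|x'|<1/2\}$ if $s_0$ is small.

Let $\delta_1\in(0,\delta_0]$ be a small number, to be chosen. The differential $A'(Q)$ is the operator $\A_Q$ with $\kappa_0=\kappa(1)$. By \eqref{uc}, there is $\vartheta\in(0,1/4]$ such that $|A'(\xi)-\A_Q|\le\delta_1$ whenever $|\xi-Q|\le2\vartheta$. In this step, the constants hidden in $\lesssim$ do not depend on $\delta$, $\delta_1$, $\vartheta$. The terms $o(\cdot)$, as $s\to0$, may depend on $\vartheta$, but are otherwise uniform.

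Set $Z=\{|Dv-Q|>\vartheta\}$, so that $|Z|\le C_\vartheta s$. In $\C_{1/2}$ define the symmetric coefficients
\[
\A=\int_0^1A'(Dv+tD\hat w)\,dt\quad\text{outside }H\cup Z,\qquad\A=\A_Q\quad\text{in }H\cup Z .
\]
Then $|\A-\A_Q|\le\delta_1$ if $s_0$ is small. Outside $H\cup Z$ we have $\A D\hat w=A(Du)-A(Dv)$. By \eqref{loc} and \eqref{frame},
\begin{equation}\label{lin}
\int\A D\hat w:D\vp=\int f\cdot\vp+\int W:D\vp
\end{equation}
for all bounded test functions $\vp\in W^{1,B}(\C_{1/2})$, where, by \eqref{pow},
\[
|W|\lesssim\gamma+(1+b(|Du|))\mathbf 1_H+s^{\beta(p_0-1)}\mathbf 1_Z .
\]
Our choice of $q$ ensures that $\|W\|_q\lesssim\delta s+o(s)$.

Let $\zeta$ be a cut-off function for $\C_{1/4}$ that equals $1$ in $\C_{1/8}$. Let $w_1$ be the test function in $W^{1,2}(\C_{1/2})$ such that
\[
\int\A Dw_1:D\vp=\int\A D\hat w:D(\zeta\vp)
\]
for all test functions $\vp\in W^{1,2}(\C_{1/2})$. It exists because $\hat w$ is Lipschitz. We estimate $w_1$ by duality. Given $F$ with $|F|\le1$, let $z$ be the test function in $W^{1,2}(\C_{1/2})$ solving $\int\A Dz:D\vp=\int F:D\vp$. By the energy estimate and Lemma \ref{linear}, $\|z\|_{L^\infty(\C_{1/4})}+\|\nabla z\|_{L^\ell(\C_{1/4})}\lesssim1$. So $\zeta z$ may be used in \eqref{lin}, and
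\[
\int F:Dw_1=\int\A D\hat w:D(\zeta z)\lesssim\|f\|_1+\|W\|_q .
\]
Hence
\begin{equation}\label{w1}
\|Dw_1\|_{L^1(\C_{1/2})}\lesssim\delta s+o(s).
\end{equation}

The function $w_2=\hat w-w_1$ solves the homogeneous linear system in $\C_{1/8}$, and $\|\nabla w_2\|_1\lesssim s$. By Lemma \ref{linear}, $y=|Dw_2|$ satisfies $\|y\|_{L^\ell(\C_{1/16})}\lesssim s$.

We now work in $\C_{1/16}$. Set $U=v+w_2$ and $Z'=Z\cup\{y>\vartheta\}$, so that $|Z'|\le C_\vartheta s$. Outside $H\cup Z'$, both $Du$ and $DU$ are within $2\vartheta$ of $Q$, and their difference is $Dw_1$. In $H\cup Z'$, by \eqref{pow},
\[
|A(Du)-A(DU)|\lesssim(1+b(|Du|))\mathbf 1_H+\big(s^{\beta(p_0-1)}+y^{p_0-1}\big)\mathbf 1_{Z'}+y^P .
\]
The integral of the right-hand side is $o(s)$, by H\"older's inequality. Together with \eqref{w1} and \eqref{frame}, this gives
\begin{equation}\label{uU}
\int_{\C_{1/16}}|A(D_\psi u)-A(DU)|\lesssim\delta s+o(s).
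\end{equation}

It remains to replace $U$ with an exact solution. For test functions in $\C_{1/16}$ we have $\int A(DU):D\vp=\int F:D\vp$, where now
\[
F=A(DU)-A(Dv)-\A Dw_2 .
\]
Outside $Z'$ we have $|DU|\approx1$ and $|F|\le2\delta_1y$, so $\Phi(|DU|,|F|)\lesssim\delta_1^2y^2$. In $Z'$, by \eqref{E}, \eqref{pow} and \eqref{Phi},
\[
\Phi(|DU|,|F|)\lesssim E(DU,Dv)+\Phi(|DU|,y)\lesssim y^{1+\sigma}+y^P .
\]
Here $\int y^P\lesssim s^P$ and $\int_{Z'}y^{1+\sigma}\le C_\vartheta s^{2+\sigma-(1+\sigma)/\ell}$. Both are $o(s^2)$, since $\ell>P$. Also, $\gamma^2B(|\nabla U|)\lesssim\gamma^2+y^P$ and $\{|DU|<1/2\}\subset Z'$.

Let $v'$ be the $\phi'$-replacement of $U$. Lemma \ref{repl}(ii) applies with $X\lesssim(\delta_1+\delta)^2s^2+o(s^2)$. Combined with \eqref{uU}, it gives $\mathcal I\lesssim(\delta_1+\delta)s+o(s)$. Choose first $\delta_1$ and $\delta$, and then $s_0$, to get $\mathcal I\le\ve s$.

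\medskip\noindent{\bf Step 3.} \emph{The case $k>1$, under \eqref{ind} alone.}
By the Sobolev inequality and duality, there is $F$ with $\|F\|_{2P}\lesssim\|f\|_k\le\delta s$ and $\int f\cdot\vp=\int F:D_\psi\vp$ for all test functions $\vp\in W^{1,B}$. By Lemma \ref{gehring}, $\int_{\C_{1/2}}B(|\nabla u|)^{1+\sigma_1}\lesssim1$. Moreover $|\{|D_\psi u|<1/2\}|\lesssim s$, because on this set either $|D_\phi v|<3/4$ or $|A(D_\psi u)-A(D_\phi v)|\gtrsim1$. By \eqref{Phi} and H\"older's inequality,
\[
\int_{\C_{1/2}}\gamma^2B(|\nabla u|)+\Phi(|D_\psi u|,|F|)\lesssim\delta^2s^2+s^{2+\sigma-(1+\sigma)/(2P)}=\delta^2s^2+o(s^2).
\]
Let $v'$ be the $\phi'$-replacement of $u$ in $\C_{1/2}$. Lemma \ref{repl}(ii) gives $\mathcal I\lesssim\delta s+o(s)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:convex}, \ref{th:lip} and \ref{th:gen}]
Theorem \ref{th:convex} is a special case of Theorem \ref{th:lip}. The other two are proved in three steps.

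\medskip\noindent{\bf Step 1.} \emph{A global bound.} We show that
\begin{equation}\label{global}
\int_\Omega b(|\nabla u|)\le C\|f\|_{L^1(\Omega)}.
\end{equation}
This is trivial if $f=0$. Otherwise normalize so that $\|f\|_1=\delta$, a small constant. We use the notation of the proof of Lemma \ref{trunc}. Let $w=u-c$, where $c=0$ for the Dirichlet problem and $\int_\Omega T_1(w)=0$ for the Neumann problem.

Testing with $T_t(w)$ gives $\int\Theta'B(|\nabla u|)\lesssim t\delta$. For $t=1$ and every $\ve>0$,
\[
|\nabla T_1(w)|\le\theta|\nabla u|\le\ve+C_\ve\Theta'B(|\nabla u|).
\]
By the Poincar\'e inequality, $|\{|w|>1\}|\le|\Omega|/2$ if $\ve$, and then $\delta$, are small. Lemma \ref{layers}, applied to $|w|$ and $1+|\nabla u|$, now gives $\int_\Omega b(|\nabla u|)\le C$. This is \eqref{global}.

\medskip\noindent{\bf Step 2.} \emph{Passing to a smaller scale.}
Let $(\phi,v,Q)$ be a model in $\C_r$, and let $\phi'$ be a convex frame. Let $v'$ be given by Proposition \ref{comp}, after scaling, and set
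\[
e''=\fint_{\C_{r/16}}|A(D_\psi u)-A(D_{\phi'}v')| .
\]
Apply Lemma \ref{level} to $v'$ in $\C_{r/16}$, observing that $(b(|D_{\phi'}v'|)-\lambda)_+\le|A(D_{\phi'}v')-A(D_\phi v)|$. We obtain a model $(\phi',v',Q')$ in $\C_{r/128}$, whose numbers satisfy
\[
\lambda'+\tau'/C_2\le\mu_0\le\lambda+C_1(e+e''),\qquad e'\le8^ne'' .
\]
The constants $C_1,C_2\ge1$ do not depend on $\ve$. For any model define
\[
\Lambda=\lambda+2C_1e+\tau/C_2 .
\]
Then $\Lambda'\le\lambda+C_1e+Ce''$. Fix $\ve$ in \eqref{compest} so small that the contribution of $\ve(e+\tau)$ to $Ce''$ is at most $C_1e+\tau/C_2$. It follows that
\begin{equation}\label{iter}
\Lambda'\le\Big(1+C\Big(\fint_{\C_r}\gamma^\rho\Big)^{1/\rho}\Big)\Lambda+C\Big(r^{k-n}\int_{\C_r}|f|^k\Big)^{1/k}.
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{Iteration.}
Let $x$ be a Lebesgue point of $b(|\nabla u|)$, let $z$ be the nearest boundary point in the definition of $\mathcal D_\rho(x)$, and put $d=d(x)$. Note that $\|f\|_1\le C\mathbf P_kf(x)$. We claim that
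\begin{equation}\label{ball}
\fint_{B_d(x)}b(|\nabla u|)\le Ce^{C\mathcal D_\rho(x)}\,\mathbf P_kf(x).
\end{equation}
If $4(1+L)d>R$, this follows from \eqref{global}. Otherwise flatten the boundary by $\psi=\psi_z$. Let $r_j=128^{-j}R/2$, and let $J$ be the last index with $r_J\ge2(1+L)d$. Choose convex frames $\phi_j$ attaining the infimum in $\omega_\rho(z,r_j)$.

Start from the model $(\phi_0,0,0)$ in $\C_{r_0}$, for which $\Lambda_0\le C\|f\|_1$ by \eqref{global}. Apply Step 2 in $\C_{r_j}$, with $\phi'=\phi_j$, for $j=0,\dots,J-1$. In the $j$-th step, $(\fint\gamma^\rho)^{1/\rho}\lesssim\omega_\rho(z,r_{j-1})+\omega_\rho(z,r_j)$, where $r_{-1}=r_0$. Since $r^{n-1}\omega_\rho(z,r)^\rho$ is non-decreasing in $r$, the sum of these terms is $\lesssim\mathcal D_\rho(x)$. In the unflattened variables $\C_{r_j}$ lies in $B_{Cr_j}(x)$, so the terms with $f$ add up to at most $C\mathbf P_kf(x)$. By \eqref{iter},
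\[
\fint_{\C_{r_J}}b(|D_\psi u|)\le\Lambda_J\le Ce^{C\mathcal D_\rho(x)}\,\mathbf P_kf(x).
\]
The unflattened image of $\C_{r_J}$ contains $B_d(x)$, and $r_J\approx d$. This proves \eqref{ball}.

Now iterate \eqref{iter} in case (I), with cylinders centered at $x$ of radii $r_j=128^{-j}d/2$. We start from the zero model, and $\gamma=0$ at every step. Thus
\[
\fint_{\C_{r_j}}b(|\nabla u|)\le\Lambda_j\le C\fint_{B_d(x)}b(|\nabla u|)+C\mathbf P_kf(x)\qquad\text{for every }j .
\]
Let $j\to\infty$, and use \eqref{ball}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $1\le k<m$, then $\|g\|_{L^k(B_r)}\le C\int_0^{|B_r|}g^*(s)s^{1/k-1}ds$ for every ball $B_r\subset\R^m$. By Fubini's theorem,
\begin{equation}\label{lor}
\int_0^\infty\Big(r^{k-m}\int_{B_r}|g|^k\Big)^{1/k}\frac{dr}r\le C\|g\|_{L^{m,1}(\R^m)}.
\end{equation}
In particular $\mathbf P_kf\le C\|f\|_{L^{n,1}(\Omega)}$ for every $n\ge2$. Since $b^{-1}$ is doubling, it suffices to show that $\mathcal D_\rho$ is bounded for each finite $\rho$.

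Cover $\partial\Omega$ by finitely many charts, and obtain the charts at all boundary points by translating these. Take $L$ larger than the sum of the Lipschitz constants of $\psi_1,\psi_2,\psi_3$. In the definition of $\omega_\rho(z,r)$, let $\phi$ be $\psi_1$ plus the linear function whose gradient is the mean of $\nabla(\psi_2+\psi_3)$ over $\{|x'|<r\}$.

The contribution of $\psi_3$ is bounded by the modulus of continuity of $\nabla\psi_3$, which is integrable against $dr/r$. If $n\ge3$, the Sobolev--Poincar\'e inequality bounds the contribution of $\psi_2$ by $Cr(\fint_{\{|x'|<r\}}|\nabla^2\psi_2|^{k_0})^{1/k_0}$, for some $k_0\in[1,n-1)$. Then \eqref{lor} applies with $m=n-1$. If $n=2$, this contribution is at most $\int_{-r}^r|\psi_2''|$. Its integral against $dr/r$ equals $\int_{-R}^R|\psi_2''(t)|\log(R/|t|)\,dt\le C\|\psi_2''\|_{L\log L}$. All these bounds are uniform in $z$.
\end{proof}

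\end{document}
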